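# Curvature of Milnor spheres by a conformal change

Claude

*Autonomous unpublished manuscript*

## Introduction

The first exotic spheres were found by Milnor [Mi] among the 3-sphere bundles over the 4-sphere, and they have been a test case for curvature conditions ever since. Gromoll and Meyer [GM] constructed a metric of nonnegative sectional curvature on one of them. Grove and Ziller [GZ] did so on all of them, and Goette, Kerin and Shankar [GKS] on all exotic 7-spheres. In a recent preprint, He, Liu and Yau [HLY] obtain positive curvature. We give a short proof of the theorem of Grove and Ziller [GZ, Theorem A], in this stronger form.

**Theorem A.** *Every Milnor sphere carries a metric of positive sectional curvature. In particular, nonnegatively curved metrics exist on ten of the* 14 *unoriented exotic* 7*-spheres.*

Like Gromoll and Meyer, we obtain the spheres as quotients. Let $G=S^3$ be the group of unit quaternions. An orthogonal representation of $G$ on $\mathbb R^n$, $n\ge2$, defines an action $g(x,s)=(gx,s)$ on $S^n\subset\mathbb R^n\times\mathbb R$. A *star bundle* is a principal right $G$-bundle $\pi:P\to S^n$ with a lift of this action to a free left action on $P$ that commutes with the principal action (cf. [Sp], [Ga]). The lift is called the *star action*, and its orbit space is written $P/\star$. Milnor's own charts exhibit his spheres as such orbit spaces, so Theorem A follows from:

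**Theorem B.** *For every star bundle $P$, the manifold $P/\star$ carries a metric of positive sectional curvature.*

What is new here is the proof. Theorem B is due to [HLY] for certain bundles over $S^7$, and to Deng, Hu and Zhang [DHZ] and Galaz-García [Ga] in general. We realize the base $S^n$ as a long convex hypersurface, give $P$ a connection metric with small fibers, and make one conformal change by the height function $s$. The curvature is then estimated with three textbook tools: the Gauss equation, O'Neill's equations, and the formula for a conformal change.

The proof in [GZ] glues two homogeneous disc bundles, whose metrics rest on a curvature formula for stretched left invariant metrics. It must then identify the resulting manifolds, which takes a Mayer–Vietoris and spectral sequence computation. None of these steps occurs here.

The closest earlier work is [HLY], to which the strategy belongs: shrink the fibers, confine the curvature of the connection to a cap, compensate for it there by a concave function, and elsewhere consider only planes orthogonal to the star orbits. In [HLY], [DHZ] and [Ga] this is carried out with two different metrics on two discs. One computes the curvature tensor for a variable fiber radius, designs two warping functions on the second disc, matches the boundary metrics, compares second fundamental forms, and applies a gluing theorem. Two observations remove all of this. First, a conformal change can replace the variable fiber radius, and its effect on curvature is essentially the trace of a Hessian. Second, on a convex hypersurface a single quadratic form governs both the curvature and the Hessian of the height function. As a result, one smooth metric works on all of $P$.

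Section 1 contains the topology and derives Theorem A from Theorem B. Theorem B is proved in Section 2, and Section 3 comments on the scope of the method.

## 1. Milnor spheres and star bundles

For a quaternion $u\neq0$ put $\hat u=u/|u|$. The Milnor sphere $M_k$, $k\in\mathbb Z$, consists of two copies of $\mathbb H\times S^3$, identified along $u\ne0$ by

$$(1.1)\qquad (u,v)\longmapsto\big(u/|u|^2,\ \hat u^{k}\,v\,\hat u^{1-k}\big).$$

It is homeomorphic to $S^7$ [Mi], and by Eells and Kuiper [EK] it represents $k(k-1)/2$ in the group $\mathbb Z_{28}$ of oriented homotopy 7-spheres. Up to sign, that is, up to orientation, the nonzero values are the ten numbers $1,3,4,6,7,8,10,11,13,14$. Thus Theorem A follows from Theorem B and the next observation (cf. [GM], [CS]).

**Proposition 1.2.** *For each $k$ there is a star bundle $P\to S^7$ with $P/\star$ diffeomorphic to $M_k$.*

*Proof.* Define $P$ by identifying two copies of $\mathbb H\times S^3\times G$ along $u\neq0$ via

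$$(u,v,q)\longmapsto\big(u/|u|^2,\ \hat uv,\ \hat u^{1-k}q\big).$$

This is a principal bundle over $M_1$. The identification commutes with the free action $g(u,v,q)=(gug^{-1},gvg^{-1},gq)$, which in turn commutes with right multiplication on $q$. The maps

$$\frac{(uv,\ v)}{\sqrt{1+|u|^2}}\qquad\text{and}\qquad\frac{(v,\ \bar uv)}{\sqrt{1+|u|^2}}$$

on the first and second chart identify $M_1$ with $S^7\subset\mathbb H^2$. There $G$ acts by conjugation, which is orthogonal and fixes a line. Hence $P$ is a star bundle.

In either chart, each star orbit meets $\{q=1\}$ once and transversally, so $P/\star$ is covered by two copies of $\mathbb H\times S^3$. The point $(u,v,1)$ is identified with $(u/|u|^2,\hat uv,\hat u^{1-k})$, which $g=\hat u^{k-1}$ moves to $(u/|u|^2,\hat u^kv\hat u^{1-k},1)$. This is (1.1). $\square$

Next we confine the twisting of a star bundle to the cap $D=\{s\le-\tfrac12\}\subset S^n$. The argument is standard (cf. [Ga, Section 3]).

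**Lemma 1.3.** *Every star bundle has a star invariant connection $\omega$ and a trivialization over $S^n\setminus D$ in which $\omega$ is the product connection and the star action is $g(y,q)=(gy,gq)$.*

*Proof.* Let $p$ lie over the north pole $(0,1)$. Then $gp=p\,\alpha(g)$ for an injective homomorphism $\alpha:G\to G$. Such a homomorphism of $S^3$ is an inner automorphism, so we can move $p$ in its fiber to arrange $gp=pg$ for all $g$.

Choose a star invariant connection by averaging. Parallel translation of $p$ along the meridians gives a smooth section $\zeta$ over the complement of the south pole, and $g\zeta(y)=\zeta(gy)g$ by uniqueness of horizontal lifts. In the trivialization $(y,q)\mapsto\zeta(y)q$ the star action thus has the stated form, and it preserves the product connection. Now combine the two connections by a partition of unity depending only on $s$, using the product connection alone on $\{s\ge-\frac34\}$. $\square$

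## 2. Connection metrics over convex hypersurfaces

In this section we prove Theorem B. Fix a star bundle $P$, a connection $\omega$ as in Lemma 1.3, and $c>0$ such that the representation satisfies $|\xi\cdot x|\le c\,|\xi||x|$ for all $x\in\mathbb R^n$ and all $\xi$ in the Lie algebra $\operatorname{Im}\mathbb H$.

We begin with the base. Given $\eta>0$, choose a smooth function $f:\mathbb R\to\mathbb R$ with

$$f(s)=s^2/2\ \text{ for } s\le0,\qquad f''>0,\qquad f'\le\eta .$$

For this it suffices to take $f''$ positive, equal to $1$ for $s\le 0$, and with $\int_0^\infty f''\le\eta$. Set

$$\Phi(x,s)=|x|^2/2+f(s),\qquad B=\{\Phi=1/2\}\subset\mathbb R^n\times\mathbb R .$$

The function $\Phi$ is proper, has its minimum at the origin, and has positive definite Hessian

$$\beta=|dx|^2+f''(s)\,ds^2 .$$

So $B$ is a smooth compact convex hypersurface, contained in $\{|x|\le1\}$. Radial projection identifies it equivariantly with $S^n$, and we regard $P$ as a bundle over $B$. From now on $s$ denotes the height function of $B$, or its pullback to $P$. The part $\{s\le0\}$ of $B$ is the round hemisphere, where radial projection is the identity. Hence *nothing near $D$ depends on $\eta$ or $f$.*

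With $N=|\operatorname{grad}\Phi|$, the second fundamental form of $B$ is $\beta/N$, and the outer unit normal has $s$-component $f'/N$. We write curvature tensors so that $R(X,Y,X,Y)$ is the sectional curvature of an orthonormal pair. The Gauss equation and the formula for the Hessian of a height function read

$$(2.1)\qquad R_B(X,Y,X,Y)=\frac{\beta(X,X)\beta(Y,Y)-\beta(X,Y)^2}{N^2},\qquad \operatorname{Hess}_Bs=-\frac{f'}{N^2}\,\beta .$$

On $P$ we use the star invariant connection metric

$$\langle\ ,\ \rangle=\pi^*\langle\ ,\ \rangle_B+\varepsilon^2|\omega|^2,\qquad 0<\varepsilon\le1 .$$

Then $\pi$ is a Riemannian submersion whose fibers are totally geodesic round spheres of radius $\varepsilon$. The letters $X,Y,Z$ denote horizontal vectors, identified with their projections to $B$, and $U,V,W$ denote vertical vectors. If $X+U,\ Y+V$ are orthonormal, then $|U\wedge V|^2=(1-|X|^2)(1-|Y|^2)-\langle X,Y\rangle^2$, and therefore

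$$(2.2)\qquad |X|^2+|Y|^2+|U\wedge V|^2\ge1 .$$

The final metric will be $e^{-2\Lambda\varepsilon^2s}\langle\ ,\ \rangle$ for a constant $\Lambda$. Up to a positive factor and an error of order $\varepsilon^4$, its curvature on a 2-plane $\sigma$ is

$$K(\sigma)=\sec(\sigma)+\Lambda\varepsilon^2\operatorname{tr}_\sigma\operatorname{Hess}s ,$$

where the right side is computed in the connection metric. We bound $K$ from below, first over $D$ and then over its complement. The first step is the counterpart of [HLY, Proposition 3.1], and it determines $\Lambda$.

**Lemma 2.3.** *There is a constant $\Lambda>0$, independent of $\eta$ and $f$, such that for all small $\varepsilon$ every 2-plane $\sigma$ at a point over $D$ satisfies $K(\sigma)\ge\varepsilon^2$.*

*Proof.* Since the fibers are totally geodesic and $D$ has curvature one, O'Neill's equations ([ON], [Be, 9.28 and 9.29]) give, in terms of his tensor $A$,

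$$\begin{aligned}
R(X,Y,X,Y)&=|X\wedge Y|^2-3|A_XY|^2, & R(X,Y,Z,U)&=\langle(\nabla_ZA)_XY,U\rangle,\\
R(X,U,Y,V)&=\langle(\nabla_UA)_XY,V\rangle+\langle A_XU,A_YV\rangle, & R(X,U,X,U)&=|A_XU|^2,\\
R(U,V,U,V)&=\varepsilon^{-2}|U\wedge V|^2, & R(U,V,W,X)&=0 .
\end{aligned}$$

We only need the sizes of the terms involving $A$. Let $e_i$ be the horizontal lifts of a local orthonormal frame on the base. Complete them to an orthonormal frame by the fields $e_\alpha$, equal to $\varepsilon^{-1}$ times the principal action fields of an orthonormal basis of $\operatorname{Im}\mathbb H$. Then $[e_i,e_j]$ is independent of $\varepsilon$, $[e_i,e_\alpha]=0$, and $|[e_\alpha,e_{\alpha'}]|\le2/\varepsilon$. By Koszul's formula, the coefficients of $\nabla_{e_i}$ in this frame are $O(1)$, and those of $\nabla_{e_\alpha}$ are $O(1/\varepsilon)$. The nonzero components of $A$ are $\pm\frac12\langle[e_i,e_j],e_\alpha\rangle$, each of which is $\varepsilon$ times a smooth function independent of $\varepsilon$. Hence, uniformly over the compact set $D$ and for unit vectors $Z,U$,

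$$A=O(\varepsilon),\qquad \nabla_ZA=O(\varepsilon),\qquad\nabla_UA=O(1).$$

So the components of $R$ with exactly one vertical entry are $O(\varepsilon)$. Those with exactly two are $O(1)$, where for $R(X,Y,U,V)$ we use the Bianchi identity.

Choose an orthonormal basis $X+U,\ Y+V$ of $\sigma$ that diagonalizes $\pi^*\langle\ ,\ \rangle_B$. Then $X\perp Y$, and hence $U\perp V$. Put $a=|X||Y|=|X\wedge Y|$ and $b=|U||V|=|U\wedge V|$. Expand $\sec(\sigma)$ and discard the nonnegative terms $R(X,V,X,V)$ and $R(U,Y,U,Y)$. For some constant $C_1$ this gives

$$\sec(\sigma)\ \ge\ a^2+\varepsilon^{-2}b^2-C_1(\varepsilon^2+\varepsilon a+ab).$$

Since $C_1(\varepsilon a+ab)\le a^2+\frac12C_1^2(\varepsilon^2+b^2)$, there is a constant $C$ such that, for small $\varepsilon$,

$$\sec(\sigma)\ \ge\ b^2-C\varepsilon^2 .$$

Over $D$ we have $\operatorname{Hess}s(X,X)=-s|X|^2\ge\frac12|X|^2$. Moreover $\operatorname{Hess}s(U,U)=0$, because the fibers are totally geodesic, and $\operatorname{Hess}s(X,U)=\langle A_X\operatorname{grad}s,U\rangle=O(\varepsilon)$. Set $\Lambda=2C+4$. If $\Lambda\varepsilon^2\le2$, then (2.2) yields

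$$K(\sigma)\ \ge\ \tfrac12\Lambda\varepsilon^2\big(b^2+|X|^2+|Y|^2\big)-C\varepsilon^2-O(\varepsilon^3)\ \ge\ 2\varepsilon^2-O(\varepsilon^3).$$

All constants depend only on $\omega$ and the round metric near $D$. $\square$

We now fix this $\Lambda$, and then fix $f$, and with it $B$, using

$$\eta=\frac1{8c^2\Lambda}.$$

**Lemma 2.4.** *There is a constant $0<\delta\le1$ such that for all small $\varepsilon$ every 2-plane $\sigma$ at a point over $B\setminus D$ which is orthogonal to the star orbit satisfies $K(\sigma)\ge\delta\varepsilon^2$.*

*Proof.* By Lemma 1.3, this part of $P$ is the Riemannian product of $B\setminus D$ with a round 3-sphere of radius $\varepsilon$. At the point $((x,s),q)$, the star action field of $\xi\in\operatorname{Im}\mathbb H$ has horizontal part $(\xi\cdot x,0)$ and vertical part $\xi q$. By compactness there is an $m>0$ with $\beta\ge m\langle\ ,\ \rangle_B$ on $B$.

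Let $X+U$ be a unit vector orthogonal to the star orbit. Choose $\xi$ with $\xi q=U$, so that $|\xi|=|U|/\varepsilon$. Since $|x|\le1$, orthogonality gives

$$|U|^2=-\langle dx(X),\xi\cdot x\rangle\le c\,\varepsilon^{-1}|U|\,|dx(X)| .$$

Hence $\varepsilon^2|U|^2\le c^2\beta(X,X)$. Once $\varepsilon^2\le mc^2$, we also have $\varepsilon^2|X|^2\le c^2\beta(X,X)$. Adding the two inequalities, we obtain

$$(2.5)\qquad \beta(X,X)\ \ge\ \frac{\varepsilon^2}{2c^2}=4\Lambda\eta\,\varepsilon^2 .$$

Now choose an orthonormal basis $X+U,\ Y+V$ of $\sigma$ that diagonalizes $\pi^*\beta$, and put $\lambda=\beta(X,X)$, $\mu=\beta(Y,Y)$. Both numbers satisfy (2.5), so $\lambda\mu\ge2\Lambda\eta\,\varepsilon^2(\lambda+\mu)$. From (2.1) and $f'\le\eta$ we get

$$\begin{aligned}
K(\sigma)&=\frac{|U\wedge V|^2}{\varepsilon^2}+\frac{\lambda\mu-\Lambda\varepsilon^2f'\,(\lambda+\mu)}{N^2}\\
&\ge\frac{|U\wedge V|^2}{\varepsilon^2}+\frac{\Lambda\eta m}{N^2}\,\varepsilon^2\big(|X|^2+|Y|^2\big).
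\end{aligned}$$

By (2.2), the lemma holds with $\delta=\min\{1,\ \Lambda\eta m/\max_BN^2\}$. $\square$

*Proof of Theorem B.* The sectional curvature of a conformal metric $e^{2\varphi}\langle\ ,\ \rangle$ is given by [Be, 1.159]

$$e^{2\varphi}\,\widetilde{\sec}(\sigma)=\sec(\sigma)-\operatorname{tr}_\sigma\operatorname{Hess}\varphi+\big|d\varphi|_\sigma\big|^2-|d\varphi|^2 .$$

Take $\varphi=-\Lambda\varepsilon^2s$. The new metric is star invariant, and a conformal change preserves orthogonality. Since $|ds|\le1$, Lemmas 2.3 and 2.4 show that for small $\varepsilon$

$$e^{2\varphi}\,\widetilde{\sec}(\sigma)\ \ge\ K(\sigma)-\Lambda^2\varepsilon^4\ \ge\ \delta\varepsilon^2-\Lambda^2\varepsilon^4>0$$

for every 2-plane $\sigma$ orthogonal to the star orbits. Give $P/\star$ the quotient metric. By O'Neill's formula [ON], each of its 2-planes has curvature at least that of its lift orthogonal to the orbits. This proves Theorem B, and with it Theorem A. $\square$

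## 3. Remarks and open problems

The choices are made in the order $\omega,\Lambda,\eta,B,\varepsilon$. The cap dictates how strong the conformal change must be. The hypersurface is then made so long that the same change does no harm to planes orthogonal to the star orbits elsewhere, and the fibers are shrunk last.

The individual deformations have precedents. Fukaya and Yamaguchi [FY] shrink fibers to obtain almost nonnegative curvature. Conformal and partially conformal changes are used to raise small curvatures by Bettiol [Bet] and by Petersen and Wilhelm [PW].

The four remaining exotic 7-spheres need no further geometry. Durán, Püttmann and Rigas [DPR, Theorem 1] show that the pullbacks of $\mathrm{Sp}(2)\to S^7$ by the octonionic power maps of $S^7$ are star bundles whose quotients represent all of $\mathbb Z_{28}$. With this input, Theorem B recovers the main theorem of [HLY].

The argument does not reprove the other theorems of [GZ], on general bundles over $S^4$, cohomogeneity one manifolds and $\mathrm{SO}(3)$ actions. It depends on the base of $P$ being a sphere, which suggests the following question.

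**Problem 3.1.** *Can the construction be adapted to $S^3$ bundles over $S^4$ with Euler class different from $\pm1$?*

## References

[Be] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[Bet] R. G. Bettiol, Positive biorthogonal curvature on $S^2\times S^2$, *Proc. Amer. Math. Soc.* 142 (2014), 4341–4353.

[CS] L. F. Cavenaghi and L. D. Sperança, On the geometry of some equivariantly related manifolds, arXiv:1708.07541.

[DHZ] S. Deng, Z. Hu and H. Zhang, Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres, arXiv:2609.32680.

[DPR] C. Durán, T. Püttmann and A. Rigas, An infinite family of Gromoll–Meyer spheres, *Arch. Math.* 95 (2010), 269–282.

[EK] J. Eells and N. H. Kuiper, An invariant for certain smooth manifolds, *Ann. Mat. Pura Appl.* 60 (1962), 93–110.

[FY] K. Fukaya and T. Yamaguchi, The fundamental groups of almost nonnegatively curved manifolds, *Ann. of Math.* 136 (1992), 253–333.

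[Ga] F. Galaz-García, Positive sectional curvature on the exotic 8-sphere and order-three homotopy 10-spheres, arXiv:2609.38126.

[GKS] S. Goette, M. Kerin and K. Shankar, Highly connected 7-manifolds and non-negative sectional curvature, *Ann. of Math.* 191 (2020), 829–892.

[GM] D. Gromoll and W. Meyer, An exotic sphere with nonnegative sectional curvature, *Ann. of Math.* 100 (1974), 401–406.

[GZ] K. Grove and W. Ziller, Curvature and symmetry of Milnor spheres, *Ann. of Math.* 152 (2000), 331–367.

[HLY] Y.-H. He, Z. Liu and S.-T. Yau, Positive sectional curvature on all smooth 7-spheres, arXiv:2609.29426.

[Mi] J. Milnor, On manifolds homeomorphic to the 7-sphere, *Ann. of Math.* 64 (1956), 399–405.

[ON] B. O'Neill, The fundamental equations of a submersion, *Michigan Math. J.* 13 (1966), 459–469.

[PW] P. Petersen and F. Wilhelm, An exotic sphere with positive sectional curvature, preprint, 2008.

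[Sp] L. D. Sperança, Pulling back the Gromoll–Meyer construction and models of exotic spheres, arXiv:1010.6039.
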